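\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}

\title{The hyperk\"ahler Arnold conjecture\\ for curved targets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\CP}{\mathbb{C}\mathrm{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\p}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\dd}{\partial\mkern-9.5mu/}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
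\newcommand{\Om}{\Omega}
\newcommand{\se}{\mathsf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\newcommand{\step}[2]{\medskip\noindent{\bf Step~#1.} {\it #2}\par\medskip\noindent\ignorespaces}

\begin{document}

\maketitle

\begin{abstract}
Hohloch, Noetzel and Salamon proved an analogue of the Arnold conjecture
for the perturbed Fueter equation on maps from a $3$-manifold to a compact
flat hyperk\"ahler manifold. We extend their lower bound to all compact
hyperk\"ahler targets, under a bound on the product of the curvature and the
squared gradient of the Hamiltonian. We then show that the conjecture is
false without such a bound. For every hyperk\"ahler K3 surface there are a
constant frame on the $3$-torus and a Hamiltonian for which the equation has
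no contractible solution. Thus in dimension four the conjecture holds
precisely for flat targets. There are counterexamples with holonomy
$\mathrm{Sp}(n)$ for every~$n$.
\end{abstract}

\section{Introduction}\label{sec:intro}

This paper asks for which targets the existence theorem of Hohloch, Noetzel
and Salamon~\cite{HNS} is true. Let $X$ be a compact connected hyperk\"ahler
manifold of dimension $4n$, with complex structures $I$, $J$, $K=IJ$,
K\"ahler forms $\om_1=\inner{I\cdot}{\cdot}$, $\om_2=\inner{J\cdot}{\cdot}$,
$\om_3=\inner{K\cdot}{\cdot}$, and curvature tensor~$R$. Let $M$ be a closed
connected $3$-manifold with a volume form $\sigma$ and a positive frame
$v_1,v_2,v_3$ of divergence free vector fields. A smooth function
$H:X\times M\to\R$ determines the {\it perturbed Fueter equation}
\begin{equation}\label{eq:fueter}
\dd f:=I\p_{v_1}f+J\p_{v_2}f+K\p_{v_3}f=\nabla H(f)
\end{equation}
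for smooth maps $f:M\to X$. Its left hand side represents the closed $1$-form
\begin{equation}\label{eq:form}
\hat f\mapsto\int_M\inner{\dd f}{\hat f}\,\sigma
\end{equation}
on the space of maps. A solution is {\it contractible} if it is homotopic to
a constant, and {\it nondegenerate} if the linearized operator is bijective.
Following Salamon~\cite{S}, we call the frame {\it regular} if the only
solutions $f:M\to\HH$ of $\dd f=0$ are the constants. Constant frames on
$\T^3=\R^3/\Z^3$ are regular, and so are the Reeb frames of Cartan
hypercontact structures.

\subsection*{Flat targets}

For these two classes of frames and flat $X$, Theorem~A of~\cite{HNS} shows
that~\eqref{eq:fueter} has a contractible solution for every $H$, and at
least $\dim H_*(X;\Z_2)$ of them if they are all nondegenerate. By the {\it
hyperk\"ahler Arnold conjecture for $X$} we mean this assertion, whether or
not $X$ is flat. Ginzburg and Hein~\cite{GH1,GH2} reproved the theorem by
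the method of Conley and Zehnder~\cite{CZ} and added a cuplength estimate
for the degenerate case. It was extended to all regular frames
in~\cite{GH2,S}. All these results require a flat target.

A Floer theory for curved targets, such as K3 surfaces, was proposed
in~\cite{HNS}. The subsequent work in this direction concerns compactness.
Walpuski~\cite{W} and Bellettini--Tian~\cite{BT} described the bubbling of
holomorphic spheres in codimension two. Rzemieniecki~\cite{Rz} showed that,
under additional assumptions on the limit, bubbling occurs only for a set of
Hamiltonians of infinite codimension. Asselle and Brilleslijper~\cite{AB}
proved a compactness theorem for certain curved cotangent disc bundles,
under smallness hypotheses.

\subsection*{Curved targets}

Our first result replaces flatness by a scale invariant inequality. Fix a
field $\F$, and let $\cl(X)$ be the largest number of classes of positive
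degree in $H^*(X;\F)$ with nonzero product.

\medskip\noindent{\bf Theorem~A.}
{\it For every regular frame on $M$ and every $n$ there is a constant
$\hbar>0$ with the following property. Let $X$ be any compact connected
hyperk\"ahler manifold of dimension $4n$ and suppose that
\begin{equation}\label{eq:small}
\|R\|_{L^\infty}\,\|\nabla H\|_{L^\infty}^2<\hbar .
\end{equation}
Then~\eqref{eq:fueter} has at least $\cl(X)+1$ contractible solutions. If
the contractible solutions are all nondegenerate, there are at least
$\dim H_*(X;\F)$ of them.}

\medskip\noindent
For flat $X$ condition~\eqref{eq:small} is empty, and we recover the lower
bounds quoted above. The condition involves neither the second derivatives
of $H$ nor the injectivity radius of $X$. One would like to remove it
altogether. Our main result says that this is impossible.

\medskip\noindent{\bf Theorem~B.}
{\it Let $X$ be one of the following.

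\smallskip\noindent{\bf (i)}
A K3 surface, with any hyperk\"ahler structure.

\smallskip\noindent{\bf (ii)}
The Hilbert scheme of $n\ge2$ points on a projective K3 surface, or a
generalized Kummer variety of an abelian surface, with any hyperk\"ahler
structure in which $I$ is the given complex structure.

\smallskip\noindent
Then there are a constant frame on $\T^3$ and a smooth function
$H:X\times\T^3\to\R$ such that~\eqref{eq:fueter} has no contractible
solution.}

\medskip\noindent
For a K3 surface the conjecture predicts $24$ solutions in this situation,
since the nondegeneracy hypothesis is vacuously satisfied. A compact
hyperk\"ahler $4$-manifold is either a flat torus or a K3 surface. So the
two theorems give a complete answer in this dimension.

\medskip\noindent{\bf Corollary.}
{\it The hyperk\"ahler Arnold conjecture holds for a compact connected
hyperk\"ahler $4$-manifold if and only if it is flat.}

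\medskip\noindent{\bf Remark.}
In Theorem~B the frame depends on $X$ and makes one circle of $\T^3$ very
short, and the Hamiltonian is very special. The theorem does not rule out a
Floer theory for generic $H$. It also leaves open the standard frames on
$S^3$ and $\T^3$, and the question whether the corollary holds in higher
dimensions.

\subsection*{Where the solutions go}

If $H$ does not depend on the short circle, then neither do the contractible
solutions, and~\eqref{eq:fueter} becomes a perturbed Cauchy--Riemann
equation on a $2$-torus. This equation sees only the holomorphic symplectic
structure of $X$. Near a rational curve $C$ of square $-2$ in a K3 surface,
that structure is the flat one on $\C^2/\pm1$, with the origin blown up.

We start with a small Morse function whose critical points all lie near $C$.
Then we add a term supported over a small disc in the torus. It deforms each
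constant solution into a map that passes through the origin of $\C^2/\pm1$
exactly once. As a map into $X$ this solution has homology class $-[C]$, so
it is no longer contractible. The main work is to show that no contractible
solutions appear elsewhere. This rests on a vanishing theorem for an
explicit real linear Cauchy--Riemann operator on the plane.

Theorem~A is proved in Section~\ref{sec:reduction}, which is independent of
the rest. Section~\ref{sec:thin} gives the reduction to two dimensions,
Section~\ref{sec:collapse} describes the geometry near the rational curve,
and Section~\ref{sec:model} contains the vanishing theorem. The proof of
Theorem~B is completed in Section~\ref{sec:proof}. The appendix supplies two
estimates for maps on the $2$-torus. The letter $c$ denotes positive
constants that may change from line to line.

\section{Finite dimensional reduction}\label{sec:reduction}

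As in~\cite{CZ,GH1}, we reduce Theorem~A to Morse theory for functions that
are quadratic at infinity. The new feature is that the equation is
quasilinear. We handle this by truncating the K\"ahler forms and showing
afterwards that the truncation does not affect the critical points.

Normalize $\sigma$ to have volume one. Multiplying the metric of $X$ and the
function $H$ by the same constant changes neither~\eqref{eq:fueter}
nor~\eqref{eq:small}. We may therefore assume that $|R|\le1$ and
$|\nabla H|^2\le\hbar$.

\subsection*{The truncated functional}

For $x\in X$ let $D$ be the linear operator $\dd$ on maps $M\to T_xX$. A
local $\mathrm{Sp}(n)$-frame of $TX$ identifies these operators with a single
self-adjoint elliptic operator on maps $M\to\HH^n$. Since the frame on $M$
is regular, $D:W^{1,p}_0\to L^p_0$ is an isomorphism for $1<p<\infty$. Here
the subscript means mean value zero. Let $\Pi$ be the projection that
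subtracts the mean value.

The forms $\om_i$ are parallel. Hence the Jacobi equation gives
$\exp_x^*\om_i-\om_{i,x}=O(|\xi|^2)$ at points $\xi$ of the unit ball in
$T_xX$, with a constant depending only on $n$. The primitive $\lambda_i$ of
this difference given by the radial homotopy is $O(|\xi|^3)$. Fix a smooth
function $\kappa:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and $0$ on
$[2,\infty)$. For small $r>0$ put
$$
\lambda_i^r:=\kappa(|\xi|/r)\lambda_i,\qquad
H^r(x,\xi,y):=H\bigl(\exp_x(\kappa(|\xi|/r)\xi),y\bigr).
$$
Then $|d\lambda_i^r|\le cr^2$ and $|\nabla_\xi H^r|\le c\sqrt\hbar$ on all of
$T_xX$, where $c$ depends only on $n$. For $x\in X$ and
$\xi\in W^{1,2}_0(M,T_xX)$ define
$$
\Phi(x,\xi):=\int_M\Bigl(\tfrac12\inner{\xi}{D\xi}
-\sum_i(\xi^*\lambda_i^r)(v_i)-H^r(x,\xi,\cdot)\Bigr)\sigma .
$$
In a local frame of $TX$ the $L^2$ gradient of $\Phi$ is
$\cF=(\p_x\Phi,\nabla_\xi\Phi)$, where
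\begin{equation}\label{eq:F}
\begin{split}
\p_x\Phi&=\int_M\Bigl(\sum_iA_i(x,\xi)\p_{v_i}\xi+A_0(x,\xi,\cdot)\Bigr)\sigma,\\
\nabla_\xi\Phi&=D\xi+\Pi\Bigl(\sum_i\Gamma_i(x,\xi)\p_{v_i}\xi
-\nabla_\xi H^r(x,\xi,\cdot)\Bigr),
\end{split}
\end{equation}
and $\inner{\Gamma_i\cdot}{\cdot}=d\lambda_i^r$. All coefficients are smooth,
and they are independent of $\xi$ for $|\xi|\ge2r$. We take $r$ so small
that, for all $x$ and $\xi$,
\begin{equation}\label{eq:half}
\Bigl\|\Pi\sum_i\Gamma_i(x,\xi)\p_{v_i}\eta\Bigr\|_{L^p}
\le\tfrac12\|D\eta\|_{L^p},\qquad \eta\in W^{1,p}_0,\quad p=2,4.
\end{equation}
By a critical point of $\Phi$ we mean a zero of $\cF$.

\begin{lemma}\label{le:true}
The constants $r$ and $\hbar$ can be chosen, depending only on $n$ and the
frame on $M$, such that the following holds. Every critical point
$u=(x,\xi)$ of $\Phi$ is smooth, and $f:=\exp_x(\xi)$ is a contractible
solution of~\eqref{eq:fueter}. Distinct critical points give distinct
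solutions. If $f$ is nondegenerate then $d\cF(u)$ is injective.
\end{lemma}

\begin{proof}
By~\eqref{eq:half} the linear operator $D+\Pi\sum_i\Gamma_i(x,\xi)\p_{v_i}$
is an isomorphism $W^{1,p}_0\to L^p_0$ for $p=2$ and $p=4$, with uniformly
bounded inverse. Hence a critical point satisfies
$\|\xi\|_{W^{1,4}}\le c\sqrt\hbar$. In particular $\xi$ is H\"older
continuous, and therefore smooth by elliptic regularity. Once $r$ is fixed
we choose $\hbar$ so small that this estimate implies $\sup|\xi|<r$.

On the set $\sup|\xi|<r$, the first two terms of $\Phi$ add up to the
integral of the $1$-form~\eqref{eq:form} along the path
$t\mapsto\exp_x(t\xi)$, $0\le t\le1$. This form is closed and vanishes at
the constant maps. Hence
$$
d\Phi(x,\xi)(\hat x,\hat\xi)=\int_M\inner{\dd f-\nabla H(f)}{\hat f}\,\sigma,
$$
where $\hat f$ is the induced variation of $f=\exp_x(\xi)$. Using parallel
transport we can write $\hat f(y)=P_1(y)\hat x+P_2(y)\hat\xi(y)$, where $P_1$
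and $P_2$ differ from the identity by $O(r^2)$. Given $\hat f$, the equation
$\int_MP_2^{-1}(\hat f-P_1\hat x)\sigma=0$ determines $\hat x$, and then
$\hat\xi$. So $(\hat x,\hat\xi)\mapsto\hat f$ is a bijection on smooth
variations. It follows that $f$ is a solution and that the kernels of the
two Hessians, which consist of smooth elements, are isomorphic.

Suppose $\exp_x(\xi)=\exp_{x'}(\xi')$ for two critical points. Give the unit
ball in $T_xX$ the metric pulled back by $\exp_x$. Lift the geodesics
$t\mapsto\exp_{x'}((1-t)\xi'(y))$ to this ball, starting at $\xi(y)$. Their
endpoints lie in the discrete set $\exp_x^{-1}(x')$, so they all equal one
point $\tilde x$, and $|\tilde x|<2r$. Since $\xi$ and $\xi'$ have mean value
zero, both $0$ and $\tilde x$ are critical points of
$p\mapsto\int_M\operatorname{dist}(p,\xi(y))^2\sigma$. For small $r$ this
function is strictly convex on the convex ball of radius $3r$
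(see Karcher~\cite{K}). Hence $\tilde x=0$ and $(x',\xi')=(x,\xi)$.
\end{proof}

\subsection*{Galerkin approximation}

The eigenspaces of $D$ with nonzero eigenvalues in $[-N,N]$ form a vector
bundle $\pi:V_N=V_N^+\oplus V_N^-\to X$, split according to sign. Both
summands are orientable, because the structure group $\mathrm{Sp}(n)$ is
connected. The $L^2$ inner product and the Levi-Civita connection define a
metric on $V_N$. Let $\Phi_N$ be the restriction of $\Phi$ to $V_N$. In a
local frame its critical points are the zeros of $\Pi_N\cF$, where $\Pi_N$
is the identity in the variable $x$ and the spectral projection in the
variable $\xi$. By~\eqref{eq:half},
\begin{equation}\label{eq:coercive}
\|\nabla_\xi\Phi_N-D\xi\|_{L^2}\le\tfrac12\|D\xi\|_{L^2}+c .
\end{equation}
In the next two lemmas $N_\nu$ is a sequence tending to infinity, and weak
convergence refers to $W^{1,2}$.

\begin{lemma}\label{le:PS}
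If $u_\nu\in V_{N_\nu}$ and $\|\nabla\Phi_{N_\nu}(u_\nu)\|\to0$, then a
subsequence converges weakly to a critical point $u$ of $\Phi$, and
$\Phi(u_\nu)\to\Phi(u)$ along it.
\end{lemma}

\begin{proof}
The sequence is bounded in $W^{1,2}$ by~\eqref{eq:coercive}. A subsequence
converges weakly, in $L^2$, and almost everywhere to some $u$. The
coefficients in~\eqref{eq:F} and in $\Phi$ then converge boundedly almost
everywhere, and they multiply at most one derivative of $\xi_\nu$. Hence
$\Phi(u_\nu)\to\Phi(u)$, and $\cF(u_\nu)$ converges to $\cF(u)$ weakly in
$L^2$. Thus $\Pi_N\cF(u)=0$ for every $N$.
\end{proof}

\begin{lemma}\label{le:unique}
Let $u$ be a critical point of $\Phi$ such that $d\cF(u)$ is injective. Let
$u_\nu$ and $u_\nu'$ be critical points of $\Phi_{N_\nu}$ that converge
weakly to $u$. Then, for large $\nu$, they are equal and nondegenerate.
\end{lemma}

\begin{proof}
Let $\tilde u_\nu=(\tilde x_\nu,\tilde\xi_\nu)$ be any sequence that
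converges to $u$ in $C^1$. Write
$$
\Gamma_i(u_\nu)\p_{v_i}\xi_\nu-\Gamma_i(\tilde u_\nu)\p_{v_i}\tilde\xi_\nu
=\Gamma_i(u_\nu)\p_{v_i}(\xi_\nu-\tilde\xi_\nu)
+\bigl(\Gamma_i(u_\nu)-\Gamma_i(\tilde u_\nu)\bigr)\p_{v_i}\tilde\xi_\nu,
$$
do the same for $A_i$, and apply the fundamental theorem of calculus to all
differences of coefficients. This gives
$\cF(u_\nu)-\cF(\tilde u_\nu)=L_\nu(u_\nu-\tilde u_\nu)$, where the
coefficients of the linear operators $L_\nu$ are uniformly bounded and
converge in measure to those of $d\cF(u)$. We claim that, for large $\nu$,
\begin{equation}\label{eq:stable}
\|\hat u\|_{W^{1,2}}\le c\,\|\Pi_{N_\nu}L_\nu\hat u\|_{L^2}
\qquad\text{whenever }\hat u=\Pi_{N_\nu}\hat u .
\end{equation}
Otherwise there is a subsequence of unit vectors
$\hat u_\nu=(\hat x_\nu,\hat\xi_\nu)$ with $\Pi_{N_\nu}L_\nu\hat u_\nu\to0$.
Every weak limit lies in the kernel of $d\cF(u)$, so $\hat u_\nu\to0$ in
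$L^2$. The terms of order zero in $L_\nu\hat u_\nu$ then tend to zero,
and~\eqref{eq:half} gives $\|D\hat\xi_\nu\|_{L^2}\to0$, a contradiction.

First take $\tilde u_\nu:=\Pi_{N_\nu}u$. As $u$ is smooth, we have
$\|\cF(\tilde u_\nu)\|_{L^2}=O(N_\nu^{-k})$ for every $k$.
By~\eqref{eq:stable} the same holds for
$\|u_\nu-\tilde u_\nu\|_{W^{1,2}}$. On the fibers of $V_N$ we have
$\|\eta\|_{C^1}\le c\|\eta\|_{W^{3,2}}\le cN^2\|\eta\|_{W^{1,2}}$. Hence
$u_\nu\to u$ in $C^1$, and likewise $u_\nu'\to u$ in $C^1$.
Now~\eqref{eq:stable} with $\tilde u_\nu:=u_\nu'$ shows that $u_\nu=u_\nu'$.
In that case $L_\nu=d\cF(u_\nu)$, so it also gives nondegeneracy.
\end{proof}

\begin{proof}[Proof of Theorem~A]
By Lemma~\ref{le:true} we may assume that $\Phi$ has a finite number $m$ of
critical points, and it suffices to estimate $m$.

Let $Q(\xi):=\frac12\int_M\inner{\xi}{D\xi}\sigma$. On $V_N$ we have
$|\Phi_N-Q|\le c(1+N\|\xi\|_{L^2})$. Hence, by~\eqref{eq:coercive}, the
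gradient of the function
$$
\Psi_N:=Q+\kappa(\|\xi\|_{L^2}/T)\,(\Phi_N-Q)
$$
has norm at least one on $\{\|\xi\|_{L^2}\ge T\}$ if $T=T(N)$ is large. So
$\Psi_N$ has the same critical points as $\Phi_N$, and it equals $Q$ outside
a compact set. Write $V^b:=\{\Psi_N\le b\}$. For large $b$ the group
$H^*(V^b,V^{-b};\F)$ is a free $H^*(X;\F)$-module, generated by the Thom
class $\Theta$ of $V_N^-$.

If the contractible solutions are nondegenerate, the three lemmas show that
for large $N$ the function $\Psi_N$ is Morse and has at most $m$ critical
points. The Morse inequalities give $m\ge\dim H_*(X;\F)$.

In general, let $b_1<\dots<b_l$ be the critical values of $\Phi$, so that
$l\le m$. Let $O'\subset O\subset X$ be the unions of the open balls of
radii $\rho$ and $2\rho$ about the base points of the critical points. Take
$\rho$ so small that the components of $O$ are contractible. By
Lemma~\ref{le:PS} there is a $\gamma>0$ such that
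$\|\nabla\Psi_N\|\ge\gamma$ outside $\pi^{-1}(O')$ for all large $N$. Choose
$0<\eps<\gamma\rho/2$ such that the intervals $[b_i-\eps,b_i+\eps]$ are
disjoint. For large $N$ their interiors contain all critical values of
$\Psi_N$, again by Lemma~\ref{le:PS}.

Consider a negative gradient flow line along which $\Psi_N$ drops by at most
$2\eps$ in time $3\eps/\gamma^2$. It must meet $\pi^{-1}(O')$, and afterwards
it cannot leave $\pi^{-1}(O)$. So the flow deforms $V^{b_i+\eps}$ into
$\{\Psi_N<b_i-\eps\}\cup\pi^{-1}(O)$. Let $a_1,\dots,a_l\in H^*(X;\F)$ have
positive degree. These classes vanish on $O$. It follows by induction on $i$
that $\Theta a_1\cdots a_i$ vanishes on $(V^{b_i+\eps},V^{-b})$. Hence
$a_1\cdots a_l=0$, and so $\cl(X)<l\le m$.
\end{proof}

\section{Thin tori}\label{sec:thin}

Write $\T^3=\R/\Z\times\Sigma$, where $\Sigma=\C/(\Z+i\Z)$ has the complex
coordinate $z=t_2-it_3$. Then $\db f=\frac12(\p_2f-I\p_3f)$ and
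$J\p_2f+K\p_3f=2J\db f$. For a smooth function $G:\Sigma\times X\to\R$
consider the equation
\begin{equation}\label{eq:CR}
J\db f=\nabla G(z,f),\qquad f:\Sigma\to X .
\end{equation}
Equations of this type were studied by Brilleslijper and Fabert~\cite{BF}.
An equivalent form of~\eqref{eq:CR} is $\om_2(\db f,\cdot)=dG_z$. Thus the
equation depends only on $I$ and on the holomorphic symplectic form
$\Om:=\om_2+i\om_3$, and not on the metric. The next lemma has an analogue
in gauge theory, due to Doan~\cite{D}.

\begin{lemma}\label{le:thin}
Let $H:=2G$ and $(v_1,v_2,v_3):=(\ell\p_1,\p_2,\p_3)$. If $\ell$ is
sufficiently large, then every contractible solution of~\eqref{eq:fueter} is
independent of $t_1$ and is a contractible solution of~\eqref{eq:CR}.
\end{lemma}

\begin{proof}
Take the inner product of~\eqref{eq:fueter} with $I\p_1f$ and integrate:
$$
\ell\int_{\T^3}|\p_1f|^2
+\int_{\T^3}\bigl(\om_3(\p_1f,\p_2f)-\om_2(\p_1f,\p_3f)\bigr)
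=\int_{\T^3}dH_z(I\p_1f).
$$
The second integral vanishes because the forms $f^*\om_i$ are exact. There
is a constant $c$ such that
$|\int_\gamma dH_z\circ I|\le c\operatorname{length}(\gamma)^2$ for all
$z\in\Sigma$ and all loops $\gamma$ in $X$. For short loops this follows
from Stokes' theorem, and for the others from the boundedness of $dH_z$.
Hence the right hand side is at most $c\int|\p_1f|^2$, and $\p_1f=0$ when
$\ell>c$.
\end{proof}

We will use the following energy identity. Let $\varpi$ be a closed
semipositive $(1,1)$-form on $(X,I)$ and put
$|\xi|_\varpi^2:=\varpi(\xi,I\xi)$. Then $f^*\varpi$ has density
$\frac12|df|_\varpi^2-2|\db f|_\varpi^2$. So every null-homologous map
$f:\Sigma\to X$ satisfies
\begin{equation}\label{eq:energy}
\int_\Sigma|df|_\varpi^2=4\int_\Sigma|\db f|_\varpi^2 .
\end{equation}

\section{Collapsing a rational curve}\label{sec:collapse}

Write the points of $\C^{2n}$ as $(w,w')$ with $w\in\C^2$ and
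$w'\in\C^{2n-2}$. For $n=1$ the variable $w'$ is absent. On each factor
$\C^2$ we use the flat hyperk\"ahler structure with
$$
J_0(w_1,w_2):=(-\bar w_2,\bar w_1),\qquad \Om_0:=dw_1\wedge dw_2 .
$$
Put $q(w):=(w_1^2,\sqrt2w_1w_2,w_2^2)$, so that $|q(w)|=|w|^2$. The map
$(q(w),w')$ embeds $Y_0:=(\C^2/\pm1)\times\C^{2n-2}$ into $\C^{2n+1}$.
Blowing up the singular locus of $Y_0$ gives the manifold
$Z=T^*\CP^1\times\C^{2n-2}$ and a proper holomorphic map
$$
g=(q,w'):Z\to\C^{2n+1}.
$$
Let $E:=\{q=0\}$ be the exceptional divisor, $C:=g^{-1}(0)\cong\CP^1$, and
$Z_r:=\{|g|<r\}$. Each $Z_r$ deformation retracts onto $C$, and $(w,w')$ are
coordinates on a double cover of $Z\setminus E$.

\begin{definition}\label{def:collapse}
We call $X$ {\bf collapsible} if there are a holomorphic open embedding
$Z_{4r}\subset(X,I)$ and a smooth closed semipositive $(1,1)$-form $\varpi$
on $X$ such that $\Om=\Om_0$ on $Z_{4r}\setminus E$, the form $\varpi$
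vanishes near $C$, and $|dg(\xi)|\le c|\xi|_\varpi$ on $Z_{4r}\setminus Z_r$.
\end{definition}

\begin{proposition}\label{prop:collapse}
Each manifold in Theorem~B is collapsible, after a rotation of $(I,J,K)$ by
an element of $\mathrm{SO}(3)$ if necessary.
\end{proposition}

\begin{lemma}\label{le:darboux}
If a neighborhood of $C$ in $Z$ is biholomorphic to an open subset of
$(X,I)$, then on a smaller neighborhood the identification can be chosen
such that $\Om=\Om_0$ away from $E$.
\end{lemma}

\begin{proof}
Pull $\Om$ back to $\{w\ne0\}\subset\C^{2n}$, near the origin. By Hartogs'
theorem it extends over $\{w=0\}$. The extension is nondegenerate, because
the zero set of its top power would be a divisor. It is invariant under the
involution $(w,w')\mapsto(-w,w')$. So its value at the origin is a sum of
symplectic forms on $\C^2$ and $\C^{2n-2}$, and we may assume that this
value is $\Om_0$. Moser's argument with the radial primitive gives
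holomorphic Darboux coordinates that commute with the involution. This change
of coordinates induces an automorphism of the germ $(Y_0,0)$ and of its
blowup.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:collapse}]
Let $X$ be a K3 surface. The facts on surfaces used here can be found
in~\cite[Chapters~III and~VIII]{BHPV}. Choose a class in $H^2(X;\Z)$ of
square $-2$, and rotate $(I,J,K)$ so that it is orthogonal to $[\om_2]$ and
$[\om_3]$. The class is then of type $(1,1)$. By Riemann--Roch, it or its
negative is represented by an effective divisor. Some irreducible component
of this divisor has negative square, and by adjunction it is a smooth
rational curve of square $-2$. Such a curve contracts to a singularity of
type $A_1$. By Lemma~\ref{le:darboux} we obtain an embedding
$Z_{5r}\subset X$ with $\Om=\Om_0$.

The form $dd^c\log|q|$ extends smoothly over $C$, as the pullback of a
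Fubini--Study form under $Z\to\CP^1$. So it is cohomologous on $Z_{5r}$ to
$t^{-1}\om_1$ for some $t>0$. We have $H^1(Z_{5r},\cO)=0$, because $Z_{5r}$
resolves a Stein space with a rational singularity. Hence
$\om_1=dd^cu$ on $Z_{5r}\setminus C$, where $u-t\log|q|$ is smooth on
$Z_{5r}$. Choose a smooth convex nondecreasing function $\gamma$ that is
constant near $-\infty$ and is the identity on $u(Z_{4r}\setminus Z_r)$. Put
$\varpi:=dd^c(\gamma\circ u)$ on $Z_{4r}$ and $\varpi:=\om_1$ elsewhere.
This form has the required properties.

In case~(ii) the Hilbert--Chow morphism $\pi$ maps $X$ onto a projective
variety $Y\subset\CP^N$. Near a cycle with exactly one double point and no
other multiple point, it is isomorphic to the blowup $Z\to Y_0$
(see Beauville~\cite{Be}). Apply Lemma~\ref{le:darboux}, and let $\zeta$ be
affine coordinates on $\CP^N$ centered at this cycle. Near $C$ the form
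$\pi^*\om_{\mathrm{FS}}$ has the potential $u=\log(1+|\zeta\circ\pi|^2)$,
which vanishes exactly on $C$. The components of $g$ are holomorphic
functions of $\zeta\circ\pi$, so this form dominates a multiple of $|dg|^2$
on $Z_{4r}$ for small $r$. Modify it as before, with $\gamma$ now constant
near zero.
\end{proof}

\section{The linear model}\label{sec:model}

A {\bf two-valued map} is a continuous map $w:\C\to\C^2/\pm1$ such that
$q(w)$ is locally of class $W^{1,4}$. Where $w\ne0$ it has local branches of
class $W^{1,4}$. Conditions on $\db w$ are imposed on these branches, almost
everywhere on $\{w\ne0\}$. Every map in $W^{1,4}_{\mathrm{loc}}(\C,\C^2)$
defines a two-valued map. The inner product on $\C^2=\R^4$ is the real one.

\begin{proposition}\label{prop:model}
There are a closed disc $B\subset\C$ about the origin, a constant $\eta>0$,
a smooth map $\phi:\C\to\C^2$, and a smooth family $S(z)$ of symmetric real
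linear endomorphisms of $\C^2$, compactly supported in $B\setminus\{0\}$,
with the following properties.

\smallskip\noindent{\bf (i)}
$J_0\db\phi=S\phi$, the map $\phi$ is constant outside $B$, and
$\phi^{-1}(0)=\{0\}$.

\smallskip\noindent{\bf (ii)}
If a two-valued map $w$ tends to zero at infinity and satisfies
\begin{equation}\label{eq:ineq}
\min_{0\le\tau\le1}\bigl|J_0\db w-\tau Sw\bigr|\le\eta\one_B|w|
\end{equation}
at almost every point where $w\ne0$, then $w\equiv0$.
\end{proposition}

We use the Carleman similarity principle in the following
form~\cite[Theorem~2.2]{FHS}. Suppose that a map $q$ of class $W^{1,4}$ from
a connected Riemann surface to $\C^3$ satisfies $|\db q|\le c|q|$. Then near
each of its zeros $q$ is the product of an invertible complex matrix function
of class $W^{1,4}$ and a holomorphic map. In particular the zeros are
isolated unless $q\equiv0$. The next lemma is a variant of B\"ar's
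eigenvalue estimate for the Dirac operator on the $2$-sphere~\cite{Ba}.

\begin{lemma}\label{le:degree}
Let $w\not\equiv0$ be a two-valued map that tends to zero at infinity and
satisfies $|\db w|\le c\one_B|w|$ for some disc $B$. Then $w$ has finitely
many zeros and
$$
\int_\C\frac{|\db w|^2}{|w|^2}\ge\pi .
$$
\end{lemma}

\begin{proof}
The map $q=q(w)$ satisfies $|\db q|\le2c\one_B|q|$ almost everywhere, since
its derivative vanishes almost everywhere on its zero set. It extends to
$S^2=\C\cup\{\infty\}$, holomorphically near $\infty$ and with
$q(\infty)=0$. By the similarity principle it has finitely many zeros, and
$u:=[w]$ extends to a $W^{1,4}$ map $S^2\to\CP^1$. Moreover, $q$ is a
section of $u^*\cO(-2)$ all of whose zeros have positive index. There is at
least one zero, so $\deg u\le-1$. For the Fubini--Study metric of area $\pi$
we have $|\db u|\le|\db w|/|w|$, and hence
$$
-\pi\ge\pi\deg u=\int_\C\bigl(|\p u|^2-|\db u|^2\bigr)
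\ge-\int_\C\frac{|\db w|^2}{|w|^2}.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:model}]
We start from an operator for which Lemma~\ref{le:degree} is sharp. It has
decaying solutions, and also a bounded solution with a zero. We perturb it
so as to destroy the former and keep the latter.

\step{1}{Construction of a family $(B_s,\eta_s,\phi_s,S^s)$ that
satisfies~(i).}
Let $\theta:=\arg z$ and define
$$
a:=\frac{1}{1+|z|^2},\qquad \se:=a\,(1,-\bar z),\qquad
\alpha(w):=w_1-zw_2 .
$$
Then $\int_\C a^2=\pi$, $|\se|^2=a$, $J_0\se=a\,(z,1)$, and
$J_0\db\se=a\se$. The orthogonal projection of $w$ onto $\C\se$ is
$\alpha(w)\se$, and $\alpha$ vanishes on $\C J_0\se$. For $z\ne0$ define
symmetric endomorphisms of norm at most $a$ by
$$
S_0w:=a\,\overline{\alpha(w)}\,\se,\qquad
S_1w:=a\cos(2\theta)\inner{w}{\mathsf n}\mathsf n,\qquad
\mathsf n:=\frac{iz\se}{|z\se|}.
$$
The map $\phi_0:=z\se$ satisfies $J_0\db\phi_0=a\bar z\se=S_0\phi_0$ and
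$S_1\phi_0=0$. Moreover $\phi_0=(z,0)+O(|z|^2)$ near zero, and
$\phi_0=(0,-1)+a\,(z,1)$.

For $0<s<1/4$ let $B_s:=\{|z|\le1/s\}$, $A_s:=\{2s\le|z|\le1/2s\}$, and
$\eta_s:=s^4$. Choose a cutoff function $\kappa_s:\C\to[0,1]$ with support
in $\{s<|z|<1/s\}$ such that $\kappa_s=1$ on $A_s$ and
$|d\kappa_s|\le c/|z|$. In this proof the constants do not depend on $s$. Put
$$
\phi_s:=\begin{cases}
\kappa_s\phi_0+(1-\kappa_s)(z,0),&|z|\le1,\\
\kappa_s\phi_0+(1-\kappa_s)(0,-1),&|z|\ge1.
\end{cases}
$$
Then $|\phi_s|\ge\frac12\min\{|z|,1\}$ and $|\db\phi_s|\le ca|\phi_s|$. The
error $m:=J_0\db\phi_s-\kappa_s(S_0+sS_1)\phi_s$ vanishes on $A_s$ and
outside the support of $\kappa_s$, and $|m|\le ca|\phi_s|$. Define
$$
S^sw:=\kappa_s(S_0+sS_1)w
+\frac{\inner{\phi_s}{w}m+\inner{m}{w}\phi_s}{|\phi_s|^2}
-\frac{\inner{m}{\phi_s}\inner{\phi_s}{w}\phi_s}{|\phi_s|^4}.
$$
This endomorphism is symmetric and~(i) holds. Moreover $|S^s|\le ca$, and
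$S^s=S_0+sS_1$ on $A_s$.

We claim that~(ii) holds for small $s$. Suppose instead that it fails for a
sequence $s\to0$, with maps $w_s$ normalized by $\max|w_s|=1$. For a
two-valued map with finitely many zeros put
$$
\cA(w):=\int_\C\Bigl(a^2-\frac{|S_0w|^2}{|w|^2}\Bigr),\qquad
\cB(w):=\int_\C\frac{\inner{S_0w}{S_1w}}{|w|^2}.
$$
Both integrands are bounded in modulus by $a^2$. The first is nonnegative
and vanishes exactly where $w\in\C\se$.

\step{2}{A subsequence of $w_s$ converges uniformly to a two-valued map $w$
with finitely many zeros such that $w(\infty)=0$, $\cA(w)=0$, and
$\cB(w)\ge0$.}
We have $\eta_s\le2s^2a$ on $B_s$. So~\eqref{eq:ineq} gives
$|\db w_s|\le ca\one_{B_s}|w_s|$, and on $A_s$ it gives
$|\db w_s|\le|(S_0+sS_1)w_s|+2s^2a|w_s|$. Since
$\int_{\C\setminus A_s}a^2\le cs^2$, Lemma~\ref{le:degree} shows that
$$
\pi\le\int_\C\frac{|(S_0+sS_1)w_s|^2}{|w_s|^2}+cs^2
\le\pi-\cA(w_s)+2s\cB(w_s)+cs^2 .
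$$
Hence $\cA(w_s)\to0$ and $\liminf\cB(w_s)\ge0$.

The maps $q_s:=q(w_s)$ satisfy $|\db q_s|\le ca|q_s|$, and the form
$a\,d\bar z$ is bounded for the round metric on $S^2$. So $q_s$ is bounded in
$W^{1,4}(S^2)$, and a subsequence converges weakly and uniformly. The limit
has the form $q(w)$, where $\max|w|=1$ and $w(\infty)=0$. It satisfies the
same differential inequality, and therefore has finitely many zeros. The
assertions about $\cA$ and $\cB$ follow by dominated convergence.

\step{3}{The function $\psi:=\alpha(w)^2$ is a nonzero polynomial of degree
at most one.}
The function $\psi_s:=\alpha(w_s)^2$ is a linear combination of the
components of $q_s$ with holomorphic coefficients. The images of $J_0S_0$
and $J_0S_1$ lie in the kernel of $\alpha$. Hence~\eqref{eq:ineq} implies
that, on $A_s$,
$$
|\db\psi_s|=2|\alpha(w_s)|\,|\alpha(\db w_s)|\le2(1+|z|^2)\eta_s .
$$
So the continuous function $\psi$ is holomorphic on $\C\setminus\{0\}$, and
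thus entire. Since $\cA(w)=0$ we have $w=\alpha(w)\se$. Therefore
$|\psi|=(1+|z|^2)|w|^2$, which is $o(|z|^2)$ and not identically zero.

\step{4}{$\cB(w)<0$.}
Let $\vartheta:=\arg\alpha(w)$, so that
$k:=\cos2\vartheta=\operatorname{Re}\psi/|\psi|$. Since $w=\alpha(w)\se$,
$$
\frac{\inner{S_0w}{S_1w}}{|w|^2}
=-a^2\cos(2\theta)\sin(\vartheta-\theta)\sin(\vartheta+\theta)
=\tfrac12a^2\cos(2\theta)\,(k-\cos2\theta).
$$
Consider a circle about the origin on which $\psi$ has no zero. By Step~3,
the argument of $\psi$ along this circle is constant, or increases
monotonically by $2\pi$, or runs once back and forth through an interval of
length less than $\pi$. In each case $\int_0^{2\pi}|\p_\theta k|\,d\theta\le4$.
Hence
$$
\int_0^{2\pi}k\cos2\theta\,d\theta
=-\frac12\int_0^{2\pi}\p_\theta k\,\sin2\theta\,d\theta
\le2<\pi=\int_0^{2\pi}\cos^22\theta\,d\theta .
$$
Integrating over the radius gives $\cB(w)<0$. This contradicts Step~2,
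so~(ii) holds for small $s$.
\end{proof}

\section{A Hamiltonian without contractible solutions}\label{sec:proof}

\begin{theorem}\label{thm:none}
If $X$ is collapsible, then there is a smooth function
$G:\Sigma\times X\to\R$ such that~\eqref{eq:CR} has no null-homologous
solution.
\end{theorem}

\subsection*{The construction}

Let $r$ and $\varpi$ be as in Definition~\ref{def:collapse}, and let
$B,\eta,\phi,S$ be as in Proposition~\ref{prop:model}. Choose $\rho>0$ such
that the set $U:=\{|w|\le\rho,\ |w'|\le2\rho\}\subset Z$ lies in $Z_r$ and
$\varpi$ vanishes on $U$. Let $\mu:\C^{2n-2}\to[0,1]$ be a smooth function
with support in $\{|w'|<2\rho\}$ that equals one on $\{|w'|\le\rho\}$.

Let $\beta:\R\to[0,1]$ be smooth and compactly supported, and define
$$
P(z,w):=\tfrac12\beta(\log|w|)\inner{S(z)w}{w}.
$$
The Hessian of $P$ in $w$ differs from $\beta(\log|w|)S$ by at most
$c(|\beta'|+|\beta''|)|S|$. We choose $\beta$ to vary so slowly that this is
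at most $\eta\one_B$. Integrating along the segment from $\tilde w$ to $w$
gives
\begin{equation}\label{eq:lip}
\bigl|\nabla P(z,w)-\nabla P(z,\tilde w)-\tau S(z)(w-\tilde w)\bigr|
\le\eta\one_B(z)|w-\tilde w|,
\end{equation}
where $\tau\in[0,1]$ is the average of $\beta(\log|\cdot|)$ over the segment.
We also arrange that $\beta(\log|w|)=1$ near the compact set
$\{t\phi(z)\mid1\le t\le2,\ z\in\supp S\}$, which does not contain zero. Then
\begin{equation}\label{eq:exact}
J_0\db(t\phi)=\nabla P(z,t\phi),\qquad 1\le t\le2 .
\end{equation}
Both~\eqref{eq:lip} and~\eqref{eq:exact} persist if $\phi$ and $P(z,w)$ are
replaced by $\lambda\phi$ and $\lambda^2P(z,w/\lambda)$. Taking $\lambda$
small we may assume that $P$ is supported in $\{0<|w|<\rho\}$ and that
\begin{equation}\label{eq:scale}
2\sup|\phi|<\rho,\qquad c_0\sup|P|\,\sup|d\mu|<\rho/2,
\end{equation}
where $c_0$ is the constant in Lemma~\ref{le:green}. The function
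$G_1:=\mu(w')P(z,w)$ is even in $w$. It defines a smooth function on
$\C\times X$ with compact support in $B\times(U\setminus E)$.

Choose a Morse function $h:X\to\R$ whose critical points $x_1,\dots,x_k$
have the coordinates $(t_j\phi(\infty),0)$, with distinct $t_j\in[1,2]$.
This is possible because the diffeomorphism group of $X$ acts transitively
on $k$-tuples of distinct points. Choose a smooth function
$\chi:\Sigma\to[0,\infty)$ of integral one that vanishes near $z=0$. For
small $\eps>0$ regard $\delta B$ as a disc in $\Sigma$ and put
$$
G^\eps(z,x):=\eps\chi(z)h(x)+\delta^{-1}G_1(z/\delta,x),\qquad
\delta:=\eps^2 .
$$
In the coordinates $F=(w,w')$, equation~\eqref{eq:CR} for $G^\eps$ reads
\begin{equation}\label{eq:flat}
J_0\db F=\eps\chi\nabla h(F)+\delta^{-1}\nabla G_1(z/\delta,F),
\end{equation}
with Euclidean gradients, because $\Om=\Om_0$. By~\eqref{eq:exact} it has
the solutions
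\begin{equation}\label{eq:Fj}
F_j^\eps(z):=(t_j\phi(z/\delta),0),
\end{equation}
extended to $\Sigma$ as constants outside $\delta B$.

\begin{remark}
Near $z=0$ the map $\phi$ is a multiple of $(z,0)$. So $F_j^\eps$ defines a
smooth solution $\Sigma\to X$ that meets $E$ at one point, with multiplicity
two. Since $C\cdot E=-2$, its homology class is $-[C]$.
\end{remark}

\subsection*{Nonexistence}

\begin{proof}[Proof of Theorem~\ref{thm:none}]
We show that $G^\eps$ has the required property for small $\eps$. Otherwise
there are null-homologous solutions $f_\nu$ for a sequence $\eps_\nu\to0$.
Write $\delta_\nu:=\eps_\nu^2$. We pass to subsequences without changing the
notation.

\step{1}{If $J\db f_\nu=\eps_\nu\chi\nabla h(f_\nu)$ for all $\nu$, then a
subsequence converges uniformly to one of the points $x_j$.}
By~\eqref{eq:energy} for the form $\om_1$ we have
$\|df_\nu\|_{L^2}\le c\eps_\nu$. Apply Lemma~\ref{le:wente} to the
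components of an embedding of $X$ into Euclidean space. It shows that a
subsequence converges uniformly to a point $x$. In a holomorphic chart about
$x$ the function $\eps_\nu^{-1}\db f_\nu=-\chi J\nabla h(f_\nu)$ has
integral zero. In the limit we obtain $\nabla h(x)=0$.

\step{2}{$f_\nu(\Sigma)\subset Z_{3r}$ for large $\nu$.}
The form $\varpi$ vanishes on $U$, so $|\db f_\nu|_\varpi\le c\eps_\nu$
everywhere. By~\eqref{eq:energy},
$\int_\Sigma|df_\nu|_\varpi^2\le c\eps_\nu^2$. Let $\psi:X\to[0,1]$ be a
smooth function of $|g|^2$ on $Z_{4r}$ that equals $0$ on $Z_{2r}$ and $1$
outside $Z_{3r}$. Since $g$ is holomorphic, we can write
$d\psi\circ I=\sum_ia_i\,db_i$, where $a_i$ and $b_i$ are smooth functions
of $g$ with compact support in $\{r<|g|<4r\}$. By
Definition~\ref{def:collapse}, the $L^2$ norms of $d(a_i\circ f_\nu)$ and
$d(b_i\circ f_\nu)$ tend to zero. Also $|\db f_\nu|\le c\eps_\nu$ wherever
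$d\psi(f_\nu)\ne0$. So $\osc(\psi\circ f_\nu)\to0$, by
Lemma~\ref{le:wente}.

If infinitely many $f_\nu$ leave $Z_{3r}$, then all but finitely many of
these miss $Z_{2r}\supset U$. By Step~1 a subsequence of them converges to a
point $x_j\in U$, which is absurd.

\medskip
The maps $g\circ f_\nu:\Sigma\to\C^{2n+1}$ are now defined and uniformly
bounded, and
$|\db(g\circ f_\nu)|\le c\eps_\nu+c\delta_\nu^{-1}\one_{\delta_\nu B}$. By
Lemma~\ref{le:green} we may assume that they converge to a constant
$(q_\infty,w_\infty')$, uniformly on compact subsets of
$\Sigma\setminus\{0\}$. The rescaled maps $g(f_\nu(\delta_\nu z))$ converge
locally uniformly on $\C$. Their limit has the form $(q(\hat w),\hat w')$,
where $\hat w$ is a two-valued map, and it tends to $(q_\infty,w_\infty')$
at infinity.

\step{3}{$q_\infty\ne0$.}
Near a point where $\hat w\ne0$ we can pass to the limit in the rescaled
equation~\eqref{eq:flat}. This gives
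$J_0\db\hat w=\mu(\hat w')\nabla P(z,\hat w)$. By~\eqref{eq:lip} with
$\tilde w=0$, the map $\hat w$ satisfies~\eqref{eq:ineq}. If $q_\infty=0$,
Proposition~\ref{prop:model} shows that $\hat w\equiv0$. Then $q\circ f_\nu$
tends to zero uniformly on $\delta_\nu B$. Since $G_1$ vanishes near $E$,
the hypothesis of Step~1 holds for large $\nu$. So a subsequence converges
to a point $x_j\notin E$, and this contradicts $q_\infty=0$.

\step{4}{For large $\nu$ the map $f_\nu$ misses $E$ and lifts to a solution
$F_\nu=(w_\nu,w_\nu'):\Sigma\to\C^{2n}$ of~\eqref{eq:flat} such that $w_\nu$
has no zero.}
By Step~3 the set $f_\nu^{-1}(E)$ is disjoint from $\supp\chi$ for large
$\nu$. Since $G_1$ vanishes near $E$, the map $f_\nu$ is holomorphic near
this set. So it meets $E$ in finitely many points, each with positive
multiplicity. The group $H_2(Z_{4r};\Z)$ is generated by $[C]$ and
$\int_C\om_1>0$. Hence $f_\nu$ is null-homologous in $Z_{4r}$, its
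intersection number with $E$ is zero, and it misses $E$.

Outside a fixed small disc about $z=0$ the map $f_\nu$ takes values in a
small ball in $Z\setminus E$. Loops outside this disc generate
$\pi_1(\Sigma)$. So $f_\nu$ lifts to the double cover of $Z\setminus E$.

\step{5}{The lifts can be chosen such that, for some $j$, a subsequence of
$F_\nu$ converges to $(t_j\phi(\infty),0)$ uniformly on $\supp\chi$.
Moreover, $\sup|w_\nu'|<\rho$ for large $\nu$.}
A subsequence converges on $\supp\chi$ to a constant $F_\infty$.
Integrate~\eqref{eq:flat} over $\Sigma$ and divide by $\eps_\nu$:
$$
\int_\Sigma\chi\nabla h(F_\nu)=O(\delta_\nu/\eps_\nu)=O(\eps_\nu).
$$
Thus $F_\infty$ lies over a critical point $x_j$ of $h$. The first assertion
follows after changing the sign of $w_\nu$ if necessary. In particular
$w_\infty'=0$, so the mean value of $w_\nu'$ tends to zero.
By~\eqref{eq:flat},
$$
|\db w_\nu'|\le c\eps_\nu
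+\sup|P|\,\sup|d\mu|\,\delta_\nu^{-1}\one_{\delta_\nu B}.
$$
The second assertion now follows from Lemma~\ref{le:green}
and~\eqref{eq:scale}.

\step{6}{The contradiction.}
Compare $F_\nu$ with the solution $F_j^{\eps_\nu}$ in~\eqref{eq:Fj}. They
are different, because $w_\nu$ has no zero and $\phi(0)=0$. Put
$$
W_\nu:=\frac{F_\nu-F_j^{\eps_\nu}}{\sup_\Sigma|F_\nu-F_j^{\eps_\nu}|}.
$$
By Step~5 we have $\mu=1$ near the values of both solutions. Subtract the
two equations~\eqref{eq:flat}. This gives
\begin{equation}\label{eq:diff}
J_0\db W_\nu=\eps_\nu\chi\Lambda_\nu W_\nu+\delta_\nu^{-1}\Xi_\nu,\qquad
|\Xi_\nu|\le c\one_{\delta_\nu B},
\end{equation}
where $\Lambda_\nu$ converges uniformly on $\supp\chi$ to the Hessian
$\Lambda$ of $h$ at $F_\infty$, and the $w'$-component of $\Xi_\nu$
vanishes. By Lemma~\ref{le:green} we may assume that $W_\nu$ converges on
$\supp\chi$ to a constant $W_\infty$, and that
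$W_\nu(\delta_\nu z)=:(y_\nu(z),y_\nu'(z))$ converges to a map $(y,y')$ on
$\C$. This map has supremum norm one and tends to $W_\infty$ at infinity.
Integrating~\eqref{eq:diff} and dividing by $\eps_\nu$ gives
$\Lambda W_\infty=0$ in the limit. Since $h$ is Morse, $W_\infty=0$.

The map $y'$ is entire and tends to zero, so it vanishes. By~\eqref{eq:lip}
we have, on every compact subset of $\C$ and for large $\nu$,
$$
J_0\db y_\nu=\tau_\nu Sy_\nu+e_\nu,\qquad
0\le\tau_\nu\le1,\qquad |e_\nu|\le\eta\one_B|y_\nu| .
$$
Take weak-$*$ limits of the functions $\tau_\nu$ and $e_\nu$ in $L^\infty$.
Since $y_\nu\to y$ locally uniformly, it follows that $y$
satisfies~\eqref{eq:ineq}. By Proposition~\ref{prop:model}, $y$ vanishes
too. This is impossible, because $(y,y')$ has supremum norm one.
\end{proof}

\begin{proof}[Proof of Theorem~B]
Rotating $(I,J,K)$ by an element of $\mathrm{SO}(3)$ has the same effect
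on~\eqref{eq:fueter} as rotating $(v_1,v_2,v_3)$ by its inverse, and this
preserves the class of positive constant frames. By
Proposition~\ref{prop:collapse} we may therefore assume that $X$ is
collapsible. Let $G$ be the function of Theorem~\ref{thm:none}, and take $H$
and the frame from Lemma~\ref{le:thin} with $\ell$ large. A contractible
solution of~\eqref{eq:fueter} would give a null-homologous solution
of~\eqref{eq:CR}, and there is none.
\end{proof}

\appendix

\section{Two estimates on the torus}\label{app:estimates}

For $z\in\Sigma$ let $|z|$ be the distance to zero, and let $\av(F)$ be the
mean value of a function $F$ on $\Sigma$. The gradient of the Green function
of the Laplacian on $\Sigma$ is bounded by $c/|z|$.

\begin{lemma}\label{le:green}
For every closed disc $B\subset\C$ about the origin there is a constant
$c_0$ such that the following holds for small $\delta>0$. If
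$F:\Sigma\to\C^m$ is smooth and $|\db F|\le A+A'\delta^{-1}\one_{\delta B}$,
then
\begin{equation}\label{eq:green}
|F(z)-\av(F)|\le c_0\Bigl(A+\frac{A'\delta}{\delta+|z|}\Bigr).
\end{equation}
Let $F_\nu$ be a uniformly bounded sequence of such maps with $A_\nu\to0$,
$\delta_\nu\to0$, and $A'$ fixed. Then, after passing to a subsequence,
$\av(F_\nu)$ converges to a constant $F_\infty$, and $F_\nu\to F_\infty$
uniformly on compact subsets of $\Sigma\setminus\{0\}$. The maps
$F_\nu(\delta_\nu\,\cdot)$ converge, locally uniformly and weakly in
$W^{1,4}_{\mathrm{loc}}$, to a map $\hat F:\C\to\C^m$ with
$$
\lim_{z\to\infty}\hat F(z)=F_\infty,\qquad
\sup_\C|\hat F|=\lim_{\nu\to\infty}\sup_\Sigma|F_\nu| .
$$
\end{lemma}

\begin{proof}
The function $F-\av(F)$ is the convolution of $\db F$ with a kernel bounded
by $c/|z|$, and $\int_{\delta B}|z-\zeta|^{-1}\le c\delta^2/(\delta+|z|)$.
This gives~\eqref{eq:green}. The rescaled maps and their $\db$-derivatives
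are uniformly bounded. So they are locally bounded in $W^{1,4}$, and a
subsequence converges as stated. By~\eqref{eq:green} we have
$|F_\nu-\av(F_\nu)|\le c_0(A_\nu+A'/T)$ on $\{|z|\ge T\delta_\nu\}$ for every
$T>0$. The remaining assertions follow by letting first $\nu$ and then $T$
tend to infinity.
\end{proof}

Wente's inequality~\cite{We} asserts that a solution of
$\Delta u=*(da\wedge db)$ satisfies
$\osc u\le c\|da\|_{L^2}\|db\|_{L^2}$. For closed surfaces see
Topping~\cite{T}. Note that every $1$-form on the compact manifold $X$ is a
finite sum $\sum_ia_i\,db_i$.

\begin{lemma}\label{le:wente}
Let $\psi,a_i,b_i$ be smooth functions on $X$ such that
$d\psi\circ I=\sum_ia_i\,db_i$. Then every smooth map $f:\Sigma\to X$
satisfies
$$
\osc(\psi\circ f)\le c\sum_i\|d(a_i\circ f)\|_{L^2}\|d(b_i\circ f)\|_{L^2}
+c\sup_\Sigma|d\psi(f)|\,|\db f| .
$$
\end{lemma}

\begin{proof}
Let $j$ be the complex structure of $\Sigma$. The $1$-form
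$\gamma:=d(\psi\circ f)\circ j-f^*(d\psi\circ I)$ is bounded pointwise by
$c|d\psi(f)|\,|\db f|$. Taking the exterior derivative gives
$$
-\Delta(\psi\circ f)
=*\sum_id(a_i\circ f)\wedge d(b_i\circ f)+*d\gamma .
$$
Wente's inequality controls the contribution of the sum. The contribution of
$d\gamma$ is at most $c\sup|\gamma|$, because the gradient of the Green
function is integrable.
\end{proof}

\end{document}
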